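# Double exponential growth for the 2D Euler equation without symmetry

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that double exponential growth of the vorticity gradient occurs for an open set of initial data, with no symmetry of the data or of the domain. The data are small perturbations of a stagnation-point flow along an arbitrary smooth, eventually flat wall. On the half-plane we obtain the same growth for a relatively open set of nonnegative compactly supported vorticities, and we determine the maximal rate in that class. The method also gives smooth compactly supported vorticities on the whole plane whose $C^{1,\gamma}$ norms grow exponentially for every $\gamma>0$.

## 1. Introduction

Consider the Euler equation $\partial_t\omega+u\cdot\nabla\omega=0$, where $u=(-\partial_2\psi,\partial_1\psi)$, $-\Delta\psi=\omega$, and $\psi=0$ on the wall. Write $H=\{x_2>0\}$ and

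$$\Gamma_-=\liminf_{t\to\infty}\frac{\log\log\|\nabla\omega(t)\|_\infty}{t},\qquad \Gamma_+=\limsup_{t\to\infty}\frac{\log\log\|\nabla\omega(t)\|_\infty}{t}.$$

Classically $\Gamma_+<\infty$ [Y].

### Known results

*With symmetry.* Kiselev and Šverák [KS] constructed a solution in the disc with $\Gamma_->0$. Xu [X] extended this to smooth domains with a symmetry axis. Zlatoš [Z2] treated the half-plane and reached the maximal rate $\frac2\pi\|\omega_0\|_\infty$. In all these works the vorticity is odd across an axis perpendicular to the wall. The axis fixes the hyperbolic point and separates the two signs of vorticity. These proofs leave open whether such growth can survive perturbations that break the symmetry.

*Without symmetry.* Linear growth is known near various steady flows [N, DEJ]. Alazard and Said [AS] proved that unbounded growth is generic. To my knowledge, the best rate on an open set of data is due to Jeong, Yao and Zhou [JYZ]:

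$$\int_0^\infty\|\nabla\omega(t)\|_\infty^{-1}\,dt<\infty .$$

They prove this superlinear bound on the torus, and for nonnegative vorticity on $H$ near the Lamb dipole.

*On the whole plane.* For smooth compactly supported data, the best known gradient growth is again that of [JYZ]. Chen and Zhang [CZ] reach $\exp(t/\log_*t)$ with finite energy and noncompact support. They also obtain double exponential growth, but with nonintegrable vorticity and unbounded initial strain. On the torus, Zlatoš [Z1] proved exponential growth of the Hessian for smooth data.

### New results

Let $\Omega$ be any smooth simply connected domain that agrees with $H$ outside a bounded set, and let $z_0\in\partial\Omega$. Let $F:\Omega\to H$ be conformal, with $F(z_0)=0$ and $F(z)=z+O(1)$ at infinity. The stream function $\frac12\operatorname{Im}F^2$ defines a steady irrotational flow $u_*$, with bounded gradient and a stagnation point at $z_0$. We consider solutions for which $u-u_*$ is given by the Biot–Savart law. Let $Y$ be the Banach space with norm

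$$\|\zeta\|_Y=\|\langle z\rangle^3\zeta\|_\infty+\|\nabla\zeta\|_\infty,\qquad \langle z\rangle=(1+|z|^2)^{1/2}.$$

Put $\operatorname{osc}\omega_0=\sup\omega_0-\inf\omega_0$.

**Theorem 1.** *For every such $\Omega,z_0$ and every $\theta\in(0,1)$, there are a smooth $\omega_*\in Y$ and $\varepsilon>0$ with the following property. If $\omega_0=\mu(\omega_*+\zeta)$ with $0<\mu<\varepsilon$ and $\|\zeta\|_Y<\varepsilon$, then*

$$(1-\theta)\frac{\operatorname{osc}\omega_0}{\pi}\le\Gamma_-\le\Gamma_+\le\frac{\operatorname{osc}\omega_0}{\pi}.$$

These data form an open subset of $Y$ that accumulates at $0$.

The next two theorems have finite energy and no background flow. Let $\mathbf 1_{\mathcal A}$ be a Sadovskii patch, that is, an energy-maximizing vortex patch that travels along the wall of $H$ and touches it (see Section 6). We take $\mathcal A$ relatively open in $\overline H$. Consider Lipschitz data on $\overline H$ with

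$$0\le\omega_0\le1+\varepsilon,\qquad \operatorname{supp}\omega_0\subset B_D,\qquad\|\omega_0-\mathbf 1_{\mathcal A}\|_{L^1(H)}\le\varepsilon. \tag{1}$$

**Theorem 2.** *For every $D>0$ and $J\in(0,1]$ there is $\varepsilon>0$ with the following property. If (1) holds and $\omega_0\ge J$ on $\{x\in\mathcal A:\operatorname{dist}(x,\overline H\setminus\mathcal A)>\varepsilon\}$, then the solution on $H$ satisfies*

$$J/\pi\le\Gamma_-\le\Gamma_+\le\|\omega_0\|_\infty/\pi .$$

For large $D$ and $J<1$, this covers smooth approximations of $\mathbf 1_{\mathcal A}$ and all uniformly close nonnegative data supported in $B_D$. Taking $J=1=\|\omega_0\|_\infty$ shows that the maximal rate for nonnegative vorticity is exactly $\|\omega_0\|_\infty/\pi$.

**Theorem 3.** *There is $D_0$ such that for every $D>D_0$ there is $\varepsilon>0$ with the following property. Let $\omega_0\in C_c^\infty(\mathbb R^2)$ be odd in $x_2$, satisfy (1) on $H$, and have $\partial_2\omega_0(x_1,0)>0$ for $0\le x_1\le D_0$. Then for every $\gamma\in(0,1]$ there is $c>0$ such that the solution on $\mathbb R^2$ satisfies*

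$$\sup_{t\le T}\|\omega(t)\|_{C^{1,\gamma}}\ge e^{cT}\qquad\text{for all large }T.$$

To my knowledge, this is the first exponential growth of a derivative norm for smooth finite-energy solutions on $\mathbb R^2$. I do not treat $\gamma=0$ in Theorem 3, nor bounded domains without symmetry.

### Method

The key lemma of [KS, X] uses reflection across the wall to write the velocity as $\Lambda(|y|)(-y_1,y_2)+O(\|\omega\|_\infty|y|)$. We apply it in the frame of a moving wall particle. Without symmetry, vorticity crosses the normal line and contributes to the strain $\Lambda$ with the wrong sign. It can do so on an unbounded number of scales, so the pointwise remainder estimate cannot be summed.

The new ingredient is an integrated estimate in which the remainder is controlled by the main term itself (Lemma 6). It implies that the total wrong-sign contribution stays bounded for all time (Proposition 7).

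## 2. The velocity

Let $K(x)=\frac1{2\pi}(x_2,-x_1)/|x|^2$. For $\rho$ on $H$, let $\tilde\rho$ be its odd extension and put $\mathcal K\rho=K*\tilde\rho$. Set

$$x^*=(-x_1,x_2),\qquad k(x)=\frac2\pi\frac{x_1x_2}{|x|^4}.$$

All three theorems concern the following equation on $H$:

$$\partial_t\omega+aU\cdot\nabla\omega=0,\qquad U=\Lambda_\infty x^*+\mathcal K\rho,\qquad\rho=\omega/a. \tag{2}$$

For Theorems 2 and 3, $a\equiv1$ and $\Lambda_\infty=0$. For Theorem 1 we use the coordinate $x=F(z)$, so that $a=|F'|^2$ and $\Lambda_\infty=1$. By boundary regularity of $F$ and Schwarz reflection near infinity, the functions $a$, $1/a$ and $\langle x\rangle|\nabla a|$ are bounded. The change of coordinates preserves $\Gamma_\pm$ and the topology of $Y$.

Unless stated otherwise, constants $c,C$ depend only on $a$.

Since $ax^*$ is globally Lipschitz, the classical theory gives a unique global solution for $\omega_0\in L^1\cap W^{1,\infty}$. The measure $|\rho|\,dx$ is transported by the flow. Put

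$$\eta=\|\omega_0\|_\infty,\qquad G(t)=3+\|\nabla\omega(t)\|_\infty/\eta,\qquad N=\log G.$$

The following variant of the bound in [Z2] proves the upper bounds in Theorems 1 and 2.

**Lemma 4.** $N'\le\frac1\pi(\operatorname{osc}\omega_0)N+C(\Lambda_\infty+\eta+\|\omega_0\|_1)$.

*Proof.* It suffices to bound the symmetric part of $\nabla(aU)(x)$. Up to an error bounded by the last term, it equals

$$\text{p.v.}\int_{|z-x|<1}\nabla K(x-z)\tilde\omega(z)\,dz .$$

For a unit vector $e$, the kernel $e\cdot\nabla K\,e$ has mean zero and $L^1$ norm $2/(\pi r)$ on the circle of radius $r$. Hence each radius $r<x_2$ contributes at most $\frac1\pi\min(\operatorname{osc}\omega_0,2r\|\nabla\omega\|_\infty)\,dr/r$.

For the radii $x_2<r<1$, replace $x$ by $(x_1,0)$, at total cost $C\eta$. By oddness the kernel becomes $k\operatorname{diag}(-1,1)$ on half-circles. There $k$ also has mean zero and norm $2/(\pi r)$, so the same bound holds. Integrate over $0<r<1$. ∎

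**Lemma 5.** *If $f,g$ have compact support and $|f|,|g|\le\eta$, then*

$$\left|\iint\frac{y_2-z_2}{|y-z|^2}f(y)g(z)\,dy\,dz\right|\le4\pi\eta\,\|y_1f\|_1^{1/2}\|y_1g\|_1^{1/2}.$$

*Proof.* In the variable $d$, the Fourier transforms of $d/(s^2+d^2)$ and $|s|/(s^2+d^2)$ are $-i\pi\operatorname{sgn}(\xi)e^{-|s\xi|}$ and $\pi e^{-|s\xi|}$. For each $\xi$, the kernel $e^{-|y_1-z_1||\xi|}$ is positive definite. Plancherel's theorem in the second coordinate and Cauchy–Schwarz therefore bound the left side by $\mathcal P(f)^{1/2}\mathcal P(g)^{1/2}$, where

$$\mathcal P(f)=\iint\frac{|y_1-z_1|}{|y-z|^2}f(y)f(z)\,dy\,dz .$$

This kernel is symmetric and has integral $\pi$ in $z_2$. Thus

$$\mathcal P(f)\le2\int|f(y)|\int_{|z_1|\le|y_1|}\pi\eta\,dz_1\,dy=4\pi\eta\|y_1f\|_1.\qquad∎$$

Let $\mathcal S_r=\{y\in H:r/2<|y|\le r\}$ and $\vartheta(s)=s/(1+s)^2$. Define

$$W(r)=\int_H|k\rho|(z)\,\vartheta(|z|/r)\,dz .$$

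Note that $W\le C\|\rho\|_\infty$, and that $W(r)$ and $W(r')$ are comparable when $r/2\le r'\le r$.

**Lemma 6 (refined key lemma).** *Let $\rho\in L^1(H)$ with $|\rho|\le\eta$. Then*

$$\mathcal K\rho(y)-\mathcal K\rho(0)=\Big(\int_{H\cap\{|z|>|y|\}}k\rho\Big)y^*+b(y),\qquad|b(y)|\le C\eta|y|.$$

*Moreover, for every measurable $E\subset\mathcal S_r$,*

$$\int_E|b\cdot\nabla k|\,|\rho|\le C\eta\Big(\int_E|k\rho|\Big)^{1/2}W(r)^{1/2}. \tag{3}$$

*Proof.* The off-diagonal entries of $\nabla K(-z)$ are even in $z_2$, and its diagonal is $\frac12k(z)(-1,1)$. Hence $b(y)=\int B(y,z)\tilde\rho(z)\,dz$, where

$$B(y,z)=K(y-z)-K(-z)-\mathbf 1_{|z|>|y|}\nabla K(-z)y .$$

By scaling, take $r=1$ and $y\in\mathcal S_1$. Taylor's formula gives $|B|\le C|z|^{-2}\vartheta(|z|)$ when $|y-z|\ge1/10$. Also, $B-K(y-z)$ is bounded for $1/4\le|z|\le3$. This proves the pointwise bound.

Let $m=\int_E|k\rho|$, so that $m\le CW(1)$. Splitting according to whether $|z_1z_2|<\theta|z|^2$ and optimizing in $\theta$ gives

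$$\int|\tilde\rho|\,|z|^{-2}\vartheta(|z|)\le C(\eta W(1))^{1/2},\qquad\int_E|\rho|\le C\big(m\sup_E|\rho|\big)^{1/2}. \tag{4}$$

Consider $b_1\partial_1k$, and note that $|\partial_1k|\le Cy_2$. Where $|y_1|\ge1/10$, we have $|b_1\partial_1k|\le C\eta|k|$. This part of $E$ contributes at most $C\eta m$.

Let $E'=E\cap\{|y_1|<1/10\}$ and $Q=\{|z_1|<1/4,\ 1/4<z_2<2\}$. On $E'$, (4) gives

$$b_1=K_1*(\rho\mathbf 1_Q)+O\big((\eta W(1))^{1/2}\big).$$

By (4) again, the error contributes at most $C\eta(mW(1))^{1/2}$. For the first term, apply Lemma 5 with $g=\rho\mathbf 1_Q$ and $f=\operatorname{sgn}(K_1*g)|\rho|\mathbf 1_{E'}$. Since $|z_1|\le C|k(z)|$ on $Q\supset E'$, we obtain the same bound.

The term $b_2\partial_2k$ is treated identically with the coordinates exchanged. One takes $g$ to be the restriction of $\tilde\rho$ to $\{|z_2|<1/4,\ 1/4<|z_1|<2\}$. ∎

## 3. The strain persists at all scales

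Let $p(t)$ be a particle trajectory on the wall. We now regard $\omega$ and $\rho$ as functions of $y=x-p(t)$, and define $W$ accordingly. Sets and integrals are restricted to $\overline H$. Put

$$\Lambda(r,t)=\Lambda_\infty+\int_{|y|>r}k\rho .$$

By Lemma 6, particles move in this frame with velocity

$$v=a(p+y)\Lambda(|y|)y^*+w,\qquad w=a(p+y)b+\big(a(p+y)-a(p)\big)U(p).$$

Write $D_t=\partial_t+v\cdot\nabla$. Let $q(t)=0$ if $a\equiv1$, and $q(t)=|U(p(t),t)|$ otherwise. Then

$$|w|\le C(\eta+q)|y|. \tag{5}$$

Let $\mathcal C=\{|y_1|\le y_2/2\}$. Fix $\lambda>0$ and $R\in(0,\infty]$, and consider the following hypotheses.

* **(H1)** $\Lambda(R,t)\ge\lambda\ge C_0\eta$.
* **(H2)** $y_1\omega\ge0$ on $B_R\setminus\mathcal C$ at time $0$. If $R<\infty$, the same holds on $\{|y|=R\}\setminus\mathcal C$ at every time.
* **(H3)** $C_0\,q(t)N(t)^{1/2}\le\lambda$.

By (H2), the particle $p$ carries zero vorticity. Hence $|\rho|\le C\eta\min(1,G|y|)$, and the wrong-sign strain

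$$M(t)=\int_{B_R}(k\rho)_-,\qquad s_-=\max(-s,0),$$

is finite and continuous.

**Proposition 7.** *There are $C_0,C_1$ such that the following holds. If (H1)–(H3) hold on $[0,T]$ and $M(0)\le\lambda/4$, then on $[0,T]$*

$$M(t)\le M(0)+C_1\eta<\lambda/2,\qquad\Lambda(r,t)\ge\lambda/2\ \ (0<r\le R),\qquad y_1\omega\ge0\text{ on }B_R\setminus\mathcal C.$$

*Proof.* By continuity, it suffices to assume $M\le\lambda/2$ on $[0,T]$ and prove $M(T)\le M(0)+C_1\eta$. All constants below are independent of $C_0$ once it is large, so we can finally require $C_0>4C_1$.

**Step 1: kinematics.** For $r\le r'\le R$ we have $\Lambda(r)\ge\Lambda(r')-M$. Therefore

$$\Lambda(r)\ge\lambda/2,\qquad\Lambda(r')\le2\Lambda(r). \tag{6}$$

By (5), $|w|\le CC_0^{-1}\lambda|y|$. So in $B_R$ the flow crosses the rays $y_2=|y_1|$ and $y_2=2|y_1|$ strictly towards the vertical axis. Moreover,

$$D_t\log|y|\ge c\Lambda(|y|)\ \text{ in }\mathcal C,\qquad D_t\log|y_1|\le-c\Lambda(|y|)\ \text{ outside }\mathcal C. \tag{7}$$

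Trace a particle in $B_R\setminus\mathcal C$ backwards. It stays outside $\mathcal C$, on the same side, until it reaches time $0$ or the circle $|y|=R$. By (H2) it has $y_1\omega\ge0$. Thus the bad set $\mathcal B=B_R\cap\{k\rho<0\}$ lies in $\mathcal C$.

**Step 2: the remainder.** The second term of $w$ is at most $Cq\min(|y|,1)$. From (3) and the second bound in (4), for $E\subset\mathcal S_r$,

$$\int_E|w\cdot\nabla k||\rho|\le C\Big(Z(r)\int_E|k\rho|\Big)^{1/2}, \tag{8}$$

where

$$Z=\eta^2W+Z_0,\qquad Z_0(r)=\eta q^2\min(Gr,1,1/r).$$

By (H3),

$$\int_0^\infty Z_0\,\frac{dr}r=\eta q^2(N+2)\le C\eta\lambda^2. \tag{9}$$

**Step 3: the absolute strain.** For $r<R$ put

$$L(r,t)=\lambda+\int_r^RW(s)\frac{ds}s=\lambda+\int|k\rho|\,\Phi(|y|)\,dy,\qquad\Phi(s)=\frac s{r+s}-\frac s{R+s}.$$

We have $0\le\Phi(s)\le\min(1,s/r,R/s)$ and $|s\Phi'|\le\Phi$. Hence

$$L(r)\le\lambda+\Lambda(r)-\Lambda(R)+2M+C\eta\le C\Lambda(r). \tag{10}$$

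We claim that

$$|\partial_tL(r)|\le C\Lambda(r)L(r). \tag{11}$$

Since $|\rho|\,dy$ is transported,

$$|\partial_tL|\le C\int\big(|\Lambda(|y|)|+\lambda\big)|k\rho|\Phi+\int|w\cdot\nabla k||\rho|\Phi .$$

Here and below we differentiate Lipschitz functions along trajectories and then integrate. This is legitimate because, on $[0,T]$, the integrands are $O(1/|y|)$ at the origin and $O(|\rho|)$ at infinity.

By (6) and $|s\,\partial_s\Lambda|\le C\eta$,

$$|\Lambda(s)|\le2\Lambda(r)+C\eta\big(\log_+(r/s)+\log_+(s/R)\big).$$

So the first integral is at most $C\Lambda(r)L+C\eta^2$. For the second, sum (8) over dyadic shells and use Young's inequality and (9). The result is at most

$$C\lambda\int|k\rho|\Phi+\frac C\lambda\int_0^\infty\Phi Z\,\frac{ds}s\le C\lambda L+\frac C\lambda\big(\eta^2(L+\eta)+\eta\lambda^2\big)\le C\lambda L .$$

This proves (11).

**Step 4: a weighted estimate.** Let $\tau=T-t$. For $\kappa\in(0,1/2)$, define

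$$h(r,t)=e^{-\kappa\lambda\tau}\big(1+\tau L(r,t)\big)^{-\kappa},\qquad\mathcal F(t)=\int_{B_R}(k\rho)_-\,h(|y|,t)\,dy.$$

Then $\mathcal F(0)\le M(0)$ and $\mathcal F(T)=M(T)$.

Since $|r\partial_rL|=W\le C\eta$, (11) gives $|D_tL|\le C\Lambda L$. Together with (10), this yields

$$D_t\log h\le\kappa\big(\lambda+L+|D_tL|/L\big)\le C\kappa\Lambda .$$

On the other hand, in $\mathcal C$,

$$y^*\cdot\nabla|k|=-4\,\frac{y_2^2-y_1^2}{|y|^2}\,|k|\le-\frac{12}5|k| .$$

Fix $\kappa$ small, depending only on $a$, so that this decay dominates the growth of $h$. By (7), bad particles can only leave $B_R$, so the boundary term has a favorable sign. Thus, in the sense of distributions,

$$\mathcal F'\le\int_{\mathcal B}h\big(-c\Lambda|k\rho|+|w\cdot\nabla k||\rho|\big).$$

Decompose $B_R$ into dyadic shells $\mathcal S_{r_j}$, and let $m_j=\int_{\mathcal B\cap\mathcal S_{r_j}}|k\rho|$. On each shell, $h$, $\Lambda$ and $Z$ are comparable to their values $h_j,\Lambda_j,Z_j$ at $r_j$. By (8) and (10),

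$$\mathcal F'\le\sum_jh_j\big(-c\Lambda_jm_j+C(m_jZ_j)^{1/2}\big)\le C\sum_j\frac{h_jZ_j}{\Lambda_j}\le C\int_0^R\frac{hZ}L\,\frac{dr}r .$$

Now $W\,dr/r=-dL$. Using this and (9),

$$\mathcal F'\le Ce^{-\kappa\lambda\tau}\Big(\eta^2\int_\lambda^\infty\frac{dL}{L(\tau L)^\kappa}+\eta\lambda\Big)\le Ce^{-\kappa\lambda\tau}\big(\eta^2(\lambda\tau)^{-\kappa}+\eta\lambda\big).$$

Integration in time gives $M(T)\le M(0)+C(\eta^2/\lambda+\eta)\le M(0)+C_1\eta$. ∎

## 4. From persistent strain to double exponential growth

We use the moving trapezoids of [KS]. As in [Z2], opening their angle gives the sharp rate. Let

$$\mathcal T(\alpha,\beta,P)=\{\alpha\le|y_1|\le\beta,\ 0\le y_2\le P|y_1|\}.$$

Fix $J_\pm\ge0$ with $J=J_++J_->0$. Call this set *filled* if $\omega\ge J_+$ on its right half and $\omega\le-J_-$ on its left half.

**Proposition 8.** *There is $C_2$ such that the following holds. Suppose that (H1)–(H3) hold for all $t\ge0$, that $M(0)\le\lambda/4$, and that $\int_0^\infty q\le1$. Suppose that $\mathcal T(\alpha_0,\beta_0,1)$ is filled at time $0$, where*

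$$\beta_0\le\min(1,R/2),\qquad J\log(\beta_0/\alpha_0)\ge C_2(\eta+M(0)).$$

*Then $\Gamma_-\ge J/\pi$.*

*Proof.* For $P\ge1$, define barriers by

$$\dot\alpha_P=\max_{|y_1|=\alpha_P,\ y_2\le P\alpha_P}v_1\operatorname{sgn}y_1,\qquad\dot\beta_P=\min_{|y_1|=\beta_P,\ y_2\le P\beta_P}v_1\operatorname{sgn}y_1 .$$

The right sides are locally Lipschitz in the barriers. By ODE comparison, no particle enters $\mathcal T(\alpha_P,\beta_P,P)$ through its vertical sides. Put $\ell_P=\log(\beta_P/\alpha_P)$.

If $|y_1|=s\le\beta_0$ and $y_2\le Ps$, then

$$v_1/y_1=-a(p)\Lambda(s)+O_P\big(\eta+q+s\Lambda(s)\big). \tag{12}$$

The integral of $k$ over the right half of $\mathcal T(\alpha,\beta,P)$ is $c_P\log(\beta/\alpha)$, where

$$c_P=\frac{P^2}{\pi(1+P^2)} .$$

Also $a(p)\rho=\omega+O(\eta|y|)$. So if the set is filled and $\beta\le\beta_0$, Proposition 7 gives

$$a(p)\big(\Lambda(\alpha)-\Lambda(\beta)\big)\ge c_PJ\log(\beta/\alpha)-C_P(\eta+M(0)). \tag{13}$$

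Consequently, while the moving trapezoid is filled,

$$\ell_P'\ge c_PJ\ell_P-C_P(\eta+M(0))-C_P\big(q+\alpha_P\Lambda(\alpha_P)+\beta_P\Lambda(\beta_P)\big). \tag{14}$$

If it is not filled, (14) still holds without the first term on the right.

**The case $P=1$.** Start the barriers at $\alpha_0,\beta_0$. The flow exits through the slanted sides, so the trapezoid stays filled. By (7), $\dot\alpha_1\le-c\alpha_1\Lambda(\alpha_1)$, and likewise for $\beta_1$. Thus the last term of (14) has time integral at most $C$. Since $J\le2\eta$, for large $C_2$ we get

$$e^{-c_1Jt}\ell_1(t)\ge\ell_1(0)-C(\eta+M(0))/J-C\ge\ell_1(0)/2 .$$

In particular $\ell_1\to\infty$.

**The case $P>1$.** Constants may now depend on $P$ and on the solution. The error in (12) is bounded uniformly in time, because $q\le\lambda$ and $\Lambda(s)\le C+C\log(1/s)$.

Choose $n$ large, and then $t_1$ so large that $\ell_1\ge2n$ for $t\ge t_1$. By (13) and the bound on $M$,

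$$\Lambda(r)-\Lambda(\beta_1)\ge cn-C\qquad(r\le e^{-n/2}\beta_1,\ t\ge t_1). \tag{15}$$

Start new barriers at $\alpha_P(t_1)=\alpha_1(t_1)$ and $\beta_P(t_1)=e^{-n}\beta_1(t_1)$. By (12) and (15), the inequality $\beta_P\le e^{-n}\beta_1$ persists. By (5) and (15), for large $n$,

$$D_t\log(y_2/|y_1|)>\log P\qquad\text{when }|y_1|\le\beta_P,\ \ 1\le y_2/|y_1|\le P .$$

Therefore a particle in $\mathcal T(\alpha_P,\beta_P,P)$ at a time $t\ge t_1+1$ was in $\mathcal T(\alpha_1,\beta_1,1)$ at time $t_1$. So the new trapezoid is filled from time $t_1+1$ on.

Moreover, $\ell_P(t_1+1)\ge\ell_1(t_1)-n-C$, which we can make arbitrarily large by increasing $t_1$. Then (14) gives $\ell_P\ge ce^{c_PJt}$.

Finally, $\|\nabla\omega\|_\infty\ge J/(2\alpha_P)\ge\frac J2e^{\ell_P}$. Hence $\Gamma_-\ge c_PJ$, and we let $P\to\infty$. ∎

## 5. Proof of Theorem 1

Work in the coordinate $x$, with $R=\infty$ and $\lambda=1$. Take

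$$\omega_*(x)=\tanh(x_1/s)\langle x\rangle^{-3}.$$

We choose $s$ small and then $\varepsilon$ small. Then $\mu/2\le\eta\le2\mu$, so (H1) holds. The restriction of $\omega_0$ to the wall has a zero $p(0)$ with $|p(0)|\le C\varepsilon s$.

**Initial conditions.** For $|x|\le s$ we have $\partial_1\omega_0\ge c\mu/s$ and $|\partial_2\omega_0|\le\mu$. Integrating along segments from $p(0)$ gives the sign required in (H2). If $|x|\ge s$ and $y\notin\mathcal C$, then $x_1$ has the sign of $y_1$ and $|x_1|\ge s/3$. Hence $|\omega_*|>|\zeta|$ there, and (H2) follows.

For $\zeta=0$ we have $M(0)=0$. By dominated convergence, $M(0)\le\mu$ when $\varepsilon$ is small.

The set $\mathcal T(s^{1/2},s^{1/4},1)$ is filled with $J_\pm=\mu(1-\theta/2)$. For small $s$ it satisfies the size condition of Proposition 8. Also $J\ge(1-\theta)\operatorname{osc}\omega_0$ for small $\varepsilon$.

**Decay of $q$.** Hypothesis (H3) holds strictly at $t=0$. Suppose it holds on $[0,T]$. By Proposition 7, the cone $\mathcal C$ is forward invariant, and both rates in (7) have size at least a constant $4\nu>0$.

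Fix $t\le T$, and consider a particle with $|y(0)|,|y(t)|\le e^{\nu t}$. If it lies in $\mathcal C$ at time $t/2$, apply the first inequality in (7) on $[t/2,t]$. Otherwise apply the second on $[0,t/2]$. In both cases $|y(t/2)|\le3e^{-\nu t}$, so these particles carry mass at most $C\mu e^{-2\nu t}$. The particles with $|y(0)|>e^{\nu t}$ carry mass at most $C\mu e^{-\nu t}$. Hence, at time $t$,

$$\int_{|y|\le e^{\nu t}}|\rho|\le C\mu e^{-\nu t},\qquad|\mathcal K\rho|_{y=0}\le C\int\frac{|\rho|}{|y|}\le C\mu e^{-\nu t/2}.$$

The wall particle therefore satisfies $\dot p_1=-a(p)p_1+O(\mu e^{-\nu t/2})$. It follows that $q(t)\le C\varepsilon e^{-ct}$.

Lemma 4 gives $N(t)\le(C_s+Ct)e^{C\varepsilon t}$. For small $\varepsilon$ we conclude that $C_0qN^{1/2}\le1/2$ on $[0,T]$. By continuity, (H3) holds for all time, and $\int_0^\infty q\le1$. Proposition 8 and Lemma 4 complete the proof. ∎

## 6. The front of a Sadovskii patch

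From now on $a\equiv1$ and $\Lambda_\infty=0$, so (H3) is automatic. Put $\|f\|_*=\int_Hx_2|f|$. Splitting the Biot–Savart integral into near and far parts gives

$$\|\mathcal Kf\|_\infty\le C\|f\|_\infty^{2/3}\|f\|_*^{1/3}. \tag{16}$$

Consider the problem of maximizing the energy $\frac12\int_H\psi\omega$ among $\omega\ge0$ with $\|\omega\|_\infty=\|\omega\|_*=1$. We use the following results of Abe, Choi, Jeong, Sim and Woo [A, case $p=\infty$]. See Sections 1.2–1.4 and Theorem 5.2 there, and [CJS] for an earlier construction.

* **(S1)** Maximizers exist. After a horizontal translation, each is even in $x_1$ and nonincreasing in $|x_1|$.
* **(S2)** There is $V>0$ such that every maximizer $\sigma$ equals $\mathbf 1_{\{\psi_\sigma>Vx_2\}}$. Its support is compact and contains a half-disc centered on the wall. With our sign convention, $\sigma(x+Vte_1)$ solves the Euler equation.
* **(S3)** Every maximizing sequence has a subsequence that converges in $\|\cdot\|_*$ to a maximizer, after horizontal translations.

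Let $\Sigma$ be the set of even maximizers. It is compact by (S3). We do not need uniqueness of the maximizer.

For $\sigma\in\Sigma$, the velocity in the traveling frame is $v^\sigma=\mathcal K\sigma+Ve_1$. On the wall, $v_1^\sigma=V-g_\sigma$, where $g_\sigma=\partial_2\psi_\sigma(\cdot,0)$. If the section of the patch at height $h$ is $(-l(h),l(h))$, then

$$g_\sigma(x_1)=\frac1\pi\int_0^\infty\Big(\arctan\frac{x_1+l(h)}h-\arctan\frac{x_1-l(h)}h\Big)\,dh .$$

Each nonzero integrand has positive derivative for $x_1<0$. Thus the difference quotients of $g_\sigma$ are bounded below by a positive constant on compact subsets of $(-\infty,0)$.

By (S2), there is a unique $f_\sigma<0$ with $g_\sigma(f_\sigma)=V$. We call $(f_\sigma,0)$ the *front*. It depends continuously on $\sigma$, by (16). The set

$$\mathcal A_\sigma=\{x\in\overline H:\psi_\sigma/x_2>V\}$$

is relatively open and invariant under the flow of $v^\sigma$. In Theorems 2 and 3, $\mathcal A=\mathcal A_{\sigma_0}$ for any fixed $\sigma_0\in\Sigma$.

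Fix a sufficiently large absolute constant $\lambda\ge2C_0$.

**Lemma 9.** *There is $R>0$, with $R\le\min(1,\min_\Sigma|f_\sigma|)$, such that the following hold for every $\sigma\in\Sigma$, in coordinates $y$ centered at the front.*

1. *$\Lambda_\sigma(r):=\int_{|y|>r}k\sigma\ge2\lambda$ for $r\le2R$.*
2. *For $0<d\le R$, we have $v_1^\sigma\ge d$ and $v_2^\sigma\ge0$ on $\Pi_d=\{y_1\le-d,\ y_2\le3d\}$.*
3. *$\{0<|y|\le2R,\ y_2\le2y_1\}\subset\mathcal A_\sigma$, and $\int_{B_R\cap\{y_1<0\}}|k|\sigma\le\lambda/8$.*

*Proof.* Apply Lemma 6 at the wall point below $y$, and at the front. This gives

$$v_1^\sigma(y)=v_1^\sigma(y_1,0)+O(y_2),\qquad v_1^\sigma(y_1,0)=-\big(\Lambda_\sigma(|y_1|)+O(1)\big)y_1. \tag{17}$$

Integrating the first identity in $y_2$ gives

$$\psi_\sigma/y_2-V=-v_1^\sigma(y_1,0)+O(y_2). \tag{18}$$

By (18) and the lower bound on the difference quotients of $g_\sigma$, near the front $\sigma=1$ on a sector $y_2<c_\sigma y_1$ and $\sigma=0$ on its mirror image. By (S1), $\sigma(y)\ge\sigma(y^*)$ whenever $y_1>0$. Hence $\Lambda_\sigma(r)$ increases to infinity as $r\downarrow0$. It is continuous in $\sigma$ for fixed $r$, so compactness gives (1).

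On $\Pi_d$, (17) and the monotonicity of $g_\sigma$ give $v_1^\sigma\ge(2\lambda-C)d$. Also $v_2^\sigma=\partial_1\psi_\sigma\ge0$ for $x_1\le0$, by (S1). This proves (2).

By (17) and (18), the sector in (3) lies in $\mathcal A_\sigma$ and its mirror image lies outside. Thus $\Lambda_\sigma(r)\ge2\lambda+c\log(2R/r)$. The same identities show that points of $\mathcal A_\sigma\cap B_R$ with $y_1<0$ satisfy $|y_1|\le C|y|/\Lambda_\sigma(|y|)$. The integral in (3) is therefore at most

$$C\int_0^R\Lambda_\sigma(r)^{-2}\,\frac{dr}r\le\frac C\lambda .\qquad∎$$

**Proposition 10.** *Let $\omega^n$ be solutions whose data satisfy (1) with $\varepsilon=1/n$, and let $d_0>0$. There are $T_0>0$, $d\in(0,d_0)$ and wall particles $p^n$ such that the following hold for large $n$.*

1. *With $T_0$ as initial time, (H1) and (H2) hold for all $t\ge T_0$, and $M(T_0)\le\lambda/4$.*
2. *$p_1^n(T_0)\to f_{\sigma_0}-VT_0-d$.*
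3. *For $t\ge T_0$, the wall particle starting at $x_1=0$ is within $R/5$ of $p^n$. The one starting at $x_1=D_0$ is at least $R$ to the right of $p^n$. Here $D_0$ depends only on $\Sigma$.*

*Proof.* **Step 1: shadowing.** The energy, $\|\omega\|_*$ and $\|\omega\|_\infty$ are conserved. So for any times $t_n$, the sequence $\omega^n(t_n)$ is maximizing, after rescaling amplitude and length by factors tending to $1$. By (S3), there are $\sigma_t\in\Sigma$ and $c_t\in\mathbb R$, depending on $n$, such that

$$\sup_{t\ge0}\|\omega^n(t,\cdot+c_te_1)-\sigma_t\|_*\to0 .$$

At $t=0$ we take the given $\sigma_0$ and $c_0=0$. We claim that for every $S$, uniformly in $t\ge0$ and $0\le s\le S$,

$$c_{t+s}-c_t+Vs\to0,\qquad\|\sigma_{t+s}-\sigma_t\|_*\to0. \tag{19}$$

Take any $t_n$, and any $s_n\to s$. Along a subsequence, $\sigma_{t_n}\to\sigma$ and $\sigma_{t_n+s_n}\to\sigma'$. The solutions $\omega^n(t_n+\cdot,\cdot+c_{t_n}e_1)$ are bounded in $L^1\cap L^\infty$. A further subsequence converges weakly, locally uniformly in time, to a weak solution with datum $\sigma$. By Yudovich uniqueness, this is the traveling wave.

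Since the limit is nonzero, the differences $c_{t_n+s_n}-c_{t_n}$ are bounded. Any limit point $c$ satisfies $\sigma'(\cdot-ce_1)=\sigma(\cdot+Vse_1)$. Evenness forces $c=-Vs$ and $\sigma'=\sigma$. This proves (19).

Use the coordinate $z=x-c_te_1$. By (16), (19) and Osgood's lemma, on time intervals of any fixed length, particle trajectories are $o(1)$-close to trajectories of $v^{\sigma_t}$. This holds forwards and backwards, uniformly in $t$ and in the particle. We refer to this as *shadowing*.

**Step 2: no vorticity runs ahead.** By compactness there are $X_0,B$ such that, for all $\sigma\in\Sigma$, we have $|v^\sigma|\le B$ everywhere and $v_1^\sigma\ge V/2$ for $|z_1|\ge X_0$. In particular $R\le|f_\sigma|\le X_0$.

By shadowing, for large $n$, every particle satisfies $|z_1(t+s)-z_1(t)|\le B+1$ for $0\le s\le1$. It also satisfies $z_1(t+1)\ge z_1(t)$ whenever $|z_1(t)|\ge X_0+B$. Hence there is $X\ge X_0$, independent of $n$, such that

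$$\operatorname{supp}\omega^n(t)\subset\{z_1\ge-X\}\qquad(t\ge0). \tag{20}$$

Likewise, the wall particle starting at $D_0=X_0+B+1$ keeps $z_1\ge X_0$.

**Step 3: choice of the wall particle.** Let $\delta=R/10$. By compactness there is $T_1$ such that, for every $\sigma$, every solution of $\dot z_1=V-g_\sigma(z_1)$ starting in $[-X-1,0]$ is within $\delta/2$ of $f_\sigma$ at all times $\ge T_1$.

Apply shadowing on intervals of length $2T_1$ and iterate. A wall particle with $z_1(t)\in[-X-1,0]$ then satisfies

$$|z_1(t')-f_{\sigma_{t'}}|\le\delta\qquad\text{for all }t'\ge t+T_1. \tag{21}$$

The wall trajectory of $v^{\sigma_0}$ starting at $-X-1$ tends to the front without reaching it. Choose $S\ge T_1$ so that its distance $d$ from the front at time $S$ is less than $\min(d_0,\delta)$. Put

$$T_2=(X+1)/d,\qquad T_0=T_2+S .$$

Let $p^n$ be the wall particle with $z_1(T_2)=-X-1$. Assertions (2) and (3) follow from shadowing, (21) and Step 2.

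**Step 4: the hypotheses.** For $t\ge T_0$, (21) gives

$$|\Lambda(R,t)-\Lambda_{\sigma_t}(R)|\le C\delta/R+o(1)\le\lambda .$$

This proves (H1).

Since $\omega^n\ge0$, (H2) only requires that $\omega^n=0$ at the relevant points with $y_1<-y_2/2$. There are two cases.

* If $|y|=R$ and $t\ge T_0$, the point lies in the strip $\Pi_{R/3}$ of $\sigma_t$, by (21).
* If $|y|\le R$ and $t=T_0$, it lies within $o(1)$ of the strip $\Pi_{\max(d,|y_1|)}$.

By Lemma 9(2), backward trajectories of $v^{\sigma_t}$ stay in these strips and move left with speed at least $d$. By shadowing, the particle had $z_1<-X$ at time $t-T_2$. By (20), it carries no vorticity.

It remains to bound $M(T_0)$. At time $T_2$, the particle $p^n$ is at distance at least $1$ from the support. The flows are uniformly Hölder on bounded time intervals, so $\omega^n(T_0)$ vanishes on a ball around $p^n(T_0)$ of radius independent of $n$. Outside this ball we may pass to the limit. Using the monotonicity in (S1) to remove the shift by $d$, and then Lemma 9(3), we obtain $\limsup_n M(T_0)\le\lambda/8$. ∎

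**Proof of Theorem 2.** If the theorem fails, there are counterexamples $\omega^n$ with $\varepsilon=1/n$. Choose $d_0$ with

$$J\log\frac R{4d_0}\ge C_2(2+\lambda),$$

and apply Proposition 10. Consider $\mathcal T(2d,R/2,1)$, centered at $p^n(T_0)$.

The vorticity vanishes on its left half, by (H2). By Proposition 10(2) and Lemma 9(3), its right half converges in the traveling frame to a compact subset of $\mathcal A$. By invariance of $\mathcal A$ and shadowing, the particles there started in a fixed compact subset of $\mathcal A$. On that subset $\omega_0^n\ge J$ for large $n$.

The trapezoid is therefore filled, with $J_+=J$ and $J_-=0$. Proposition 8 and Lemma 4 give the asserted bounds, a contradiction. ∎

## 7. Proof of Theorem 3

Arguing by contradiction as above, we may assume that assertions (1) and (3) of Proposition 10 hold for the solution. Proposition 7 then applies for $t\ge T_0$. As in [Z1], we use a bound on a higher norm to linearize the flow at small scales. Constants may now depend on the solution and on $\gamma$.

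Fix $T$, and put

$$\mathcal G=2+\sup_{t\le T}\|\omega(t)\|_{C^{1,\gamma}},\qquad\theta=\gamma/12 .$$

By oddness and Proposition 7,

$$\nabla v(0,t)=\Lambda_0(t)\operatorname{diag}(-1,1),\qquad\Lambda_0(t):=\Lambda(0+,t)\ge\lambda/2 .$$

The Schauder estimate gives $[\nabla v]_{C^{1/2}}\le C\mathcal G$. So for $r=c\mathcal G^{-2}\le R$,

$$|\nabla v(y,t)-\nabla v(0,t)|\le\theta\Lambda_0(t)\qquad(|y|\le r,\ T_0\le t\le T). \tag{22}$$

**A particle carrying vorticity.** By (7) and Proposition 10(3), at time $t_1=T_0+C\log\mathcal G$ the wall particle starting at $0$ is within $r/20$ of $p$. If $t_1\ge T$, then $\mathcal G\ge ce^{cT}$ already. So assume $t_1<T$.

Let $\chi$ be the flow map on the wall at time $t_1$. The image of $[0,D_0]$ covers the interval $r/20\le y_1\le r/10$. By the mean value theorem, some point $\xi$ of this interval comes from a label at which $\chi'\ge r/(20D_0)$.

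On the wall, $D_t\partial_2\omega=(\partial_1v_1)\partial_2\omega$. Thus the initial value of $\partial_2\omega$ is multiplied by $\chi'$, and $\partial_2\omega(\xi,0,t_1)\ge cr$. It follows that

$$\omega(\xi,h,t_1)\ge crh\qquad\text{for }0<h\le h_0:=c(r/\mathcal G)^{1/\gamma}\le r/100 .$$

Put $\Theta=\int_{t_1}^T\Lambda_0\,dt$ and $h=h_0e^{-(1+\theta)\Theta}$. Let $y(t)$ be the particle with $y(t_1)=(\xi,h)$. By (22), in $B_r\cap H$,

$$v_2\le(1+\theta)\Lambda_0y_2,\qquad v_1\operatorname{sgn}y_1\le-\Lambda_0|y_1|+\theta\Lambda_0|y| .$$

Hence $y_2\le h_0$ and $|y_1|\le r/10$ throughout $[t_1,T]$.

**A nearby particle carrying none.** For $d>0$, let $y'(t)$ be the particle with $y'(T)=y(T)-de_1$. Set $\Delta=y-y'$. Going backwards in time, as long as $\Delta_1\le r/2$, (22) shows that:

* the condition $|\Delta_2|\le\Delta_1/2$ is preserved, so both particles stay in $B_r$;
* $\log\Delta_1$ increases at rate at least $(1-2\theta)\Lambda_0$.

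Increase $d$ from $0$ until $\Delta_1(t_1)=r/2$. Then $d\le e^{-(1-2\theta)\Theta}$. At time $t_1$ we have $y_1'\le-2r/5$ and $0<y_2'\le r/3$. So $y'(t_1)$ lies to the left of $\mathcal C$, where $\omega=0$ by Proposition 7.

At time $T$, the vorticity is nonnegative on the horizontal line through $y'(T)$ and vanishes at that point. Hence $\partial_1\omega$ vanishes there too. Therefore

$$crh_0e^{-(1+\theta)\Theta}\le\omega(y(T),T)\le\mathcal G\,d^{1+\gamma}\le\mathcal G\,e^{-(1+\gamma)(1-2\theta)\Theta}.$$

Since $(1+\gamma)(1-2\theta)-(1+\theta)\ge\gamma/2$, we get $e^{\gamma\Theta/2}\le C\mathcal G^C$. Finally,

$$\Theta\ge\tfrac\lambda2(T-T_0-C\log\mathcal G),$$

and so $\mathcal G\ge ce^{cT}$. ∎
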